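\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\outv}{\mathrm{out}}
\newcommand{\inv}{\mathrm{in}}

\begin{document}
\title{Deterministic Local 2-Approximation of\\ Vertex Cover Takes $\Theta(\Delta)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Since 2010 it has been known that a deterministic distributed algorithm can find a \emph{$2$-approximation of minimum vertex cover} in $O(\Delta)$ rounds in graphs of maximum degree $\Delta$, independently of the number of nodes $n$. The known lower bound, $\Omega(\log\Delta/\log\log\Delta)$, is exponentially smaller. We close this gap: every such algorithm needs at least $\lfloor\Delta/2\rfloor-2$ rounds, even in unweighted bipartite graphs, and $\Delta/2+O(\log\Delta)$ rounds suffice. If the running time may depend on $n$, the deterministic round complexity is $\frac12\min\{\Delta,\log^* n\}\pm O(\log\Delta)$. We also determine, up to a constant factor and for all $\Delta$ and $\eps\le 1/2$, the best $n$-independent running time of a deterministic $(2+\eps)$-approximation.
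\end{abstract}

\section{Introduction}

Call a deterministic distributed algorithm \emph{local} if its running time depends only on the maximum degree $\Delta$. For minimum vertex cover, the best approximation ratio of a local algorithm is exactly $2$ \cite{AFPRSU,CHW,LW}, and this ratio can be reached in $O(\Delta)$ rounds \cite{AS}. The algorithm finds a maximal fractional matching, and that task is known to need $\Omega(\Delta)$ rounds \cite{GHS17}. It has remained open whether some other method finds the vertex cover faster. We show that there is no such method: the ratio $2$ itself costs $\Omega(\Delta)$ rounds.

\subsection{Maximal fractional matching is hard}

A \emph{fractional matching} of a graph $G=(V,E)$ is a function $x\colon E\to[0,1]$ in which the load $x[v]=\sum_{e\ni v}x(e)$ of each node is at most $1$. It is \emph{maximal} if every edge has an endpoint of load $1$. In that case the nodes of load $1$ form a vertex cover of at most twice the minimum size \cite{BE}.

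This application motivates the study of maximal fractional matchings in distributed computing. {\AA}strand et al.\ \cite{AFPRSU} found one in $O(\Delta^2)$ rounds, and {\AA}strand and Suomela \cite{AS} in $O(\Delta)$ rounds. G\"o\"os, Hirvonen, and Suomela \cite{GHS17} proved that local algorithms need $\Omega(\Delta)$ rounds. Dahal and Suomela \cite{DS} proved that they also need denominators as large as $2^{\lfloor\Delta/2\rfloor}$. Maximal fractional matchings are also used in recent work on the exact factor $2$ in graphs that exclude a minor \cite{ASW}.

The lower bounds of \cite{GHS17,DS} are about the edge values that an algorithm outputs. A vertex cover algorithm outputs one bit per node and does not have to certify its approximation ratio, so these bounds do not apply to it.

\subsection{Ratios above 2 are easier}

For constant $\eps>0$, a $(2+\eps)$-approximation takes only $O(\log\Delta/\log\log\Delta)$ rounds \cite{BCS}. This matches the lower bound of Kuhn, Moscibroda, and Wattenhofer \cite{KMW}. The dependence on $\eps$ can be made logarithmic \cite{BEKS18}, and $O(\log\Delta+\log(1/\eps))$ rounds suffice for all $\eps$ \cite{BEKS19}.

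There are also fast algorithms whose running time depends on $n$. Taking $\eps<1/n$ gives ratio $2$ in $O(\log n)$ rounds \cite{BEKS19}. Randomized algorithms reach ratio $2$ in $O(\log\Delta+\operatorname{poly}\log\log n)$ rounds \cite{BEPS}, and ratio $2+\eps$ for constant $\eps$ in $O(\log n/\log^2\log n)$ rounds \cite{DP}.

\subsection{What about the ratio 2 itself?}

For local $2$-approximation, these results leave everything between $\log\Delta/\log\log\Delta$ and $\Delta$ open. There is a good reason to expect the smaller answer. In a regular graph, the set of all nodes is a $2$-approximation. In an irregular graph, nodes can use the irregularities to break symmetry and drop a few nodes from the cover. One might hope that these savings always pay for the error of a $(2+\eps)$-approximation with $\eps=1/\operatorname{poly}\Delta$.

We show that this hope fails. There are bipartite graphs whose two sides have different sizes, although no node can break symmetry for $\Omega(\Delta)$ rounds.

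\subsection{Contributions}

All results are for deterministic algorithms in the LOCAL model, with $\Delta\ge2$. Our main result is the following lower bound.

\begin{theorem}[Lower bound]\label{thm:lower}
Any algorithm that finds a $2$-approximation of minimum vertex cover in $n$-node graphs of maximum degree $\Delta$ needs at least
\[
\min\Bigl\{\lfloor\Delta/2\rfloor-2,\ \tfrac12(\log^* n-\log^*\Delta)-O(1)\Bigr\}
\]
rounds. This holds even in unweighted bipartite graphs.
\end{theorem}

Both leading constants are correct:

\begin{theorem}[Upper bound]\label{thm:upper}
A $2$-approximation of minimum vertex cover can be found in $\frac12\min\{\Delta,\log^* n\}+O(\log\Delta)$ rounds.
\end{theorem}

\begin{corollary}
The fastest local $2$-approximation takes $(\frac12+o(1))\Delta$ rounds. No algorithm finds a $2$-approximation in $o(\Delta)+o(\log^* n)$ rounds.
\end{corollary}

In particular, \cref{thm:lower} implies the deterministic $\Omega(\Delta)$ lower bound of \cite{GHS17} for maximal fractional matching.

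The same methods give the whole trade-off between running time and approximation ratio. Let $\tau(\Delta,\eps)$ be the least $T$ such that, for every $n$, some $T$-round algorithm finds a $(2+\eps)$-approximation in $n$-node graphs of maximum degree $\Delta$.

\begin{theorem}[Trade-off]\label{thm:tradeoff}
Let $0<\eps\le1/2$, $\alpha=\log\Delta$, and $\beta=\log(1/\eps)$. Then
\[
\tau(\Delta,\eps)=\Theta\Bigl(\min\Bigl\{\Delta,\ \frac{\alpha+\beta}{\log(\alpha/\beta+\beta/\alpha)}\Bigr\}\Bigr),
\]
where the hidden constants are absolute.
\end{theorem}

For constant $\eps$ this is the bound of \cite{KMW,BCS}. \cref{tab:comparison} lists some other cases.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Ratio & Prior lower bound \cite{KMW} & Prior upper bound & This work\\
\midrule
$2+1/\Delta$ & $\Omega(\log\Delta/\log\log\Delta)$ & $O(\log\Delta)$ \cite{BEKS19} & $\Theta(\log\Delta)$\\
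$2+2^{-\sqrt\Delta}$ & $\Omega(\log\Delta/\log\log\Delta)$ & $O(\sqrt\Delta)$ \cite{BEKS19} & $\Theta(\sqrt\Delta/\log\Delta)$\\
$2+2^{-\Delta}$ & $\Omega(\log\Delta/\log\log\Delta)$ & $O(\Delta)$ \cite{AS} & $\Theta(\Delta/\log\Delta)$\\
$2$ & $\Omega(\log\Delta/\log\log\Delta)$ & $O(\Delta)$ \cite{AS} & $(\frac12+o(1))\Delta$\\
\bottomrule
\end{tabular}
\caption{Round complexity of local algorithms for vertex cover.}\label{tab:comparison}
\end{table}

\subsection{Key new ideas}

If two adjacent nodes must produce the same output, both must join the cover. So we want a bipartite graph with unequal sides in which \emph{every} node looks like one of its neighbors. The two existing techniques do not provide such a graph for $\Omega(\Delta)$ rounds.
\begin{enumerate}
\item The construction of \cite{KMW} hides a large imbalance. It pays for each round by multiplying the degree, so it stops before $\log\Delta$ rounds.
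\item The constructions of \cite{GHS17,DS} pay only one self-loop per step, but they keep a self-loop at every node. A graph of this kind has a perfect fractional matching, so the set of all nodes is a $2$-approximation.
\end{enumerate}

Our construction has no self-loops. It starts from the complete bipartite graph $K_{k,k-1}$, familiar from Tutte's factor gadgets \cite{Tutte}. In a proper $k$-edge-coloring of this graph, each node misses at most one color. Our nodes are the \emph{words} of length $k-1$ whose letters are nodes of $K_{k,k-1}$. The edge of color $i$ changes the last letter of the longest prefix in which no letter misses $i$. A word is too short to miss all colors, so one of its edges changes only the final letter. We show that it takes about $k$ rounds to see that letter. Yet the two sides of the graph differ in size by exactly one.

We also have to make unique identifiers useless at almost all nodes. The general method of \cite{GHS13} does this for constant running times, by applying Ramsey's theorem to entire neighborhoods. The resulting tower is too high for \cref{thm:lower}. The speedup theorem \cite{GRB} used in \cite{DS} does not apply either, as an approximation ratio is not locally checkable. We instead use round elimination to find \emph{one} node at which the identifiers do not help, and the minimax theorem to turn this into a graph in which they help \emph{almost nowhere}.

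\section{Preliminaries}

\subsection{Graphs and packings}

We write $[q]=\{1,\dots,q\}$ and $\log=\log_2$. The minimum size of a vertex cover is denoted by $\OPT$. For node weights $\rho\colon V\to\mathbb R_{>0}$, let $\rho(U)=\sum_{v\in U}\rho(v)$. A \emph{$\rho$-packing} is a function $y\colon E\to\mathbb R_{\ge0}$ with $y[v]\le\rho(v)$ for all $v$. Its size is $|y|=\sum_e y(e)$, and the \emph{residual} of $v$ is $\rho(v)-y[v]$. A fractional matching $x$ is a packing for unit weights, and it satisfies $|x|\le\OPT$.

\subsection{Model of computing}

In the LOCAL model \cite{Linial}, the nodes of a simple graph exchange messages of unbounded size with their neighbors in synchronous rounds. Initially a node knows $n$, the degree bound $\Delta$, its own degree, and its unique identifier. It refers to its incident edges by port numbers. At the end it announces whether it belongs to the cover. The upper bounds allow identifiers from $[n^{O(1)}]$, and the lower bounds hold already for identifiers from $[n]$.

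After $T$ rounds, the output of $v$ is a function of its \emph{view}. This is the tree of non-backtracking walks of length at most $T$ from $v$, annotated with identifiers, degrees, and port numbers.

\subsection{Labeled trees and rules}

Let $F$ be the free group on generators $a_1,\dots,a_k$. We regard it as a $2k$-regular tree with an edge from $v$ to $va_i$ for all $v$ and $i$. Let $B_t$ be the set of reduced words of length at most $t$. For $t\ge1$ and adjacent $u,v$ we have $uB_t\cap vB_t=uB_{t-1}\cup vB_{t-1}$.

A \emph{node rule} of radius $t$ with $c$ values is a function $\chi$ from $[q]^{B_t}$ to a set of size $c$. Given a labeling $\xi\colon F\to[q]$, the value of $\chi$ at $v$ is $\chi(g\mapsto\xi(vg))$. The rule is \emph{flat at $v$} if it has the same value at $v$ and at all $2k$ neighbors of $v$. Flatness at the identity $1$ depends only on the labels in $B_{t+1}$.

A \emph{$k$-graph} $H$ is a finite simple graph whose edges are oriented and marked with generators, so that each node has at most one outgoing and at most one incoming edge marked $a_i$. For a node $h$ and a reduced word $g$, we obtain $hg$ by following the letters of $g$ from $h$, where $a_i^{-1}$ means traversing an edge backwards. If an edge is missing, $hg$ is undefined. For each fixed $g$, the partial map $h\mapsto hg$ is injective.

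\section{Lower bound result}

In this section we prove \cref{thm:lower} and the lower bound of \cref{thm:tradeoff}. We begin with the finite objects from which the hard graphs are built.

\subsection{Patterns}

\begin{definition}[pattern]
A \emph{$k$-pattern} is a finite nonempty set $P$ with a function $\sgn\colon P\to\{+1,-1\}$ and $k$ sign-reversing partial involutions $s_1,\dots,s_k$. That is, whenever $s_i(w)$ is defined, we have $s_i(s_i(w))=w$ and $\sgn s_i(w)=-\sgn w$. The \emph{imbalance} of $P$ is $\frac1{|P|}\sum_{w\in P}\sgn w$.
\end{definition}

Thus a pattern is a bipartite multigraph with a proper $k$-edge-coloring. We let both $a_i$ and $a_i^{-1}$ act on $P$ as $s_i$. This defines $wg$ for a reduced word $g$, unless one of the steps is undefined. Let
\[
D_t(w)=\{g\in B_t: wg\text{ is defined}\}.
\]
This subtree of $F$ describes the surroundings of $w$ up to distance $t$.

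\begin{definition}[$t$-loopy]
A pattern is \emph{$t$-loopy} if for every $w\in P$ there is a color $i$ such that $s_i(w)$ is defined and $D_t(s_i(w))=D_t(w)$.
\end{definition}

A $t$-loopy pattern is also $t'$-loopy for all $t'\le t$.

\subsection{High-level plan}

In \cref{ssec:pattern} we construct patterns that are both loopy and imbalanced.

\begin{lemma}\label{lem:pattern}
Let $m,p,d,\ell$ be positive integers with $p<m$ and $\ell(m-p)<m$. Let $k=m^d$ and $L=d\ell$. There is an $(L-1)$-loopy $k$-pattern with $(m+p)^L$ elements and imbalance $\bigl(\frac{m-p}{m+p}\bigr)^L$.
\end{lemma}

In \cref{ssec:flat,ssec:transfer} we turn any such pattern into a hard instance for the LOCAL model.

\begin{lemma}\label{lem:transfer}
There is an absolute constant $C_0$ such that the following holds. Let $P$ be a $(T+1)$-loopy $k$-pattern with imbalance $\gamma>0$, and let
\[
\log^* n\ge 2T+\log^*(k|P|)+C_0.
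\]
Then every $T$-round algorithm that finds a vertex cover in $n$-node bipartite graphs of maximum degree at most $2k$ outputs more than $(2+\gamma)\OPT$ nodes in one of them.
\end{lemma}

The lower bounds follow by choosing the parameters.

\begin{proof}[Proof of \cref{thm:lower}]
Let $k=\lfloor\Delta/2\rfloor$. We may assume $k\ge3$. Apply \cref{lem:pattern} with $m=k$, $p=\ell=k-1$, and $d=1$. The pattern is $(k-2)$-loopy, its imbalance is positive, and it has at most $\Delta^\Delta$ elements. Hence $\log^*(k|P|)\le\log^*\Delta+O(1)$. Now \cref{lem:transfer} rules out every running time $T$ with $T\le k-3$ and $2T\le\log^* n-\log^*\Delta-O(1)$.
\end{proof}

\begin{proof}[Proof of the lower bound in \cref{thm:tradeoff}]
Write $\tau=\tau(\Delta,\eps)$. First, $\tau\ge1$. Indeed, in a $0$-round algorithm at most one identifier can ever make a non-isolated node stay out of the cover, since two such nodes could be adjacent. The algorithm therefore takes all nodes of some $3$-node path. So we may ignore additive constants, and we may assume $\Delta\ge4$.

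For parameters as in \cref{lem:pattern}, the two lemmas give
\begin{equation}\label{eq:param}
\tau\ge d\ell-1\qquad\text{if}\qquad 2m^d\le\Delta\quad\text{and}\quad d\ell\log\frac{m+p}{m-p}\le\beta.
\end{equation}
This also holds trivially for $d=0$. We always take $d=\lfloor(\alpha-1)/\log m\rfloor$, so that $2m^d\le\Delta$.

If $\beta\le2\alpha$, let $m=\lceil3\alpha/\beta\rceil+1$ and $p=\ell=1$. Then $d\log\frac{m+1}{m-1}\le 3\alpha/(m-1)\le\beta$. Hence $\tau\ge d-1$. This is the desired bound, because $\log m=\Theta(\log(\alpha/\beta+\beta/\alpha))$.

If $\beta>2\alpha$, let
\[
m=\min\bigl\{\lfloor\Delta/2\rfloor,\ \lfloor\beta/(2\alpha)\rfloor+1\bigr\},\qquad p=\ell=m-1.
\]
Then $m\ge2$, $d\ge1$, and $d\ell\log(2m-1)\le2\ell\alpha\le\beta$, so \eqref{eq:param} applies. If $m=\lfloor\Delta/2\rfloor$, then $d\ell=\Omega(\Delta)$. Otherwise $\ell\ge\beta/(4\alpha)$, $d\ge\alpha/(4\log m)$, and $m\le\beta/\alpha$. These give $d\ell\ge\beta/(16\log(\beta/\alpha))$.
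\end{proof}

\subsection{Proof of Lemma \ref{lem:pattern}}\label{ssec:pattern}

\paragraph{Letters.}
The alphabet consists of $m$ positive letters, the elements of $\mathbb Z_m$, and $p$ negative letters $\bar1,\dots,\bar p$. For each \emph{digit} $z\in\mathbb Z_m$ and each $j\in[p]$, we declare the positive letter $z-j$ and the negative letter $\bar\jmath$ to be \emph{$z$-partners}. For a fixed $z$, these $p$ pairs are disjoint.

A letter \emph{allows} $z$ if it has a $z$-partner. A negative letter allows all digits, and a positive letter allows all but $m-p$ digits.

\paragraph{Words and colors.}
Let $P$ be the set of all words $w=w_1\cdots w_L$ over this alphabet. The sign of a word is the product of the signs of its letters. Then $|P|=(m+p)^L$ and $\sum_w\sgn w=(m-p)^L$, which gives the stated imbalance.

The $k$ colors are the vectors $i=(i_1,\dots,i_d)\in\mathbb Z_m^d$. Split the $L$ positions into $d$ blocks of $\ell$ positions each, and let $b(j)$ be the block of position $j$. We say that position $j$ of $w$ allows color $i$ if the letter $w_j$ allows the digit $i_{b(j)}$.

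\paragraph{Edges.}
If position $1$ of $w$ does not allow $i$, then $s_i(w)$ is undefined. Otherwise, let $j$ be the largest index such that positions $1,\dots,j$ all allow $i$. We obtain $s_i(w)$ by replacing $w_j$ with its $i_{b(j)}$-partner.

The new letter also allows $i_{b(j)}$, so the word $s_i(w)$ has the same index $j$. Hence $s_i$ is an involution on its domain. It reverses the sign, so $P$ is a $k$-pattern.

\paragraph{Views depend on prefixes.}
We claim that for $0\le t\le L$, the first $t$ letters of $w$ determine $D_t(w)$. This is clear for $t=0$, so let $t\ge1$.

The first letter determines whether $s_i(w)$ is defined. Suppose it is, and let $j$ be as above. The first $t$ letters determine whether $j<t$. If $j<t$, they also determine $j$ and the new letter. If $j\ge t$, the first $t-1$ letters do not change. In both cases, the first $t$ letters of $w$ determine the first $t-1$ letters of $s_i(w)$. By induction they determine $D_{t-1}(s_i(w))$.

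The set $D_t(w)$ consists of the identity and of the reduced words $a_i^{\pm1}g$ such that $s_i(w)$ is defined and $g\in D_{t-1}(s_i(w))$. The claim follows.

\paragraph{Conclusion.}
Fix a word $w$. The letters of one block disallow at most $\ell(m-p)<m$ digits in total. So for each block $b$ we can choose a digit $i_b$ that all of its letters allow. Every position of $w$ then allows the color $i=(i_1,\dots,i_d)$, and $s_i(w)$ differs from $w$ only in the last letter. By the claim, $D_{L-1}(s_i(w))=D_{L-1}(w)$. \qed

\subsection{Making identifiers useless}\label{ssec:flat}

We first show that every node rule is flat with a probability that does not depend on $q$. This is a version of the lower bound for weak coloring by Balliu, Hirvonen, Olivetti, and Suomela \cite{BHOS}. We follow their round elimination argument, which builds on \cite{BFH}, and include the proof because we need the height of the tower.

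\begin{lemma}\label{lem:flat}
For all $k,c\ge1$ and $t\ge0$ there is a $\pi>0$ with
\[
\log^*(1/\pi)\le2t+\log^*(kc)+O(1)
\]
such that the following holds for every $q$. If the labels are independent and uniform in $[q]$, then every node rule of radius $t$ with $c$ values is flat at $1$ with probability at least $\pi$.
\end{lemma}

\begin{proof}
An \emph{edge rule} of radius $t\ge1$ consists of one function for each generator $a_i$. It assigns a value to the edge $(v,va_i)$ based on the labels in $vB_t\cap va_iB_t$, in the same way for all $v$. It is \emph{flat at $v$} if, for each $i$, the incoming and the outgoing $a_i$-edge of $v$ have the same value.

Fix a threshold $\theta>0$. A value is \emph{likely}, given some labels, if its conditional probability is at least $\theta$. If there are $c$ values, the actual value fails to be likely with probability at most $c\theta$.

\emph{From nodes to edges.} Take a node rule of radius $t\ge1$ with $c$ values. Define an edge rule of radius $t$ as follows. The value of $(u,v)$ is the pair formed by the set of likely values at $u$ and the set of likely values at $v$, given the labels in $uB_t\cap vB_t$. This rule has $4^c$ values. Suppose it is flat at $1$ with probability at least $\pi'$.

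With probability at least $\pi'-2kc\theta$, the edge rule is flat at $1$ and the value $z$ at node $1$ is likely from the point of view of each incident edge. This event depends only on the labels in $B_t$. When it occurs, $z$ is likely for the head of the incoming $a_i$-edge. By flatness it is then likely for the head $a_i$ of the outgoing $a_i$-edge. The same argument for tails shows that $z$ is likely for $a_i^{-1}$.

The sets $uB_t\setminus B_t$ are disjoint for distinct neighbors $u$ of $1$. So, given the labels in $B_t$, the values at the neighbors are independent, and each equals $z$ with probability at least $\theta$. Thus the original rule is flat at $1$ with probability at least
\begin{equation}\label{eq:step}
(\pi'-2kc\theta)\,\theta^{2k}.
\end{equation}

\emph{From edges to nodes.} Take an edge rule of radius $t\ge1$ with $c$ values. Define a node rule of radius $t-1$ as follows. The value at $v$ lists, for each of its $2k$ edges, the set of likely values of that edge, given the labels in $vB_{t-1}$. This rule has $4^{kc}$ values. Suppose it is flat at $1$ with probability at least $\pi'$.

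With probability at least $\pi'-2kc\theta$, the node rule is flat at $1$ and, for each $i$, the value of the edge $(1,a_i)$ is likely for both of its endpoints. By flatness, node $1$ then finds this value likely for its own incoming $a_i$-edge as well. So with at least this probability the labels in $B_{t-1}$ have the following property: for each $i$, some value is likely for both $a_i$-edges of node $1$. Given these labels, the values of the $2k$ edges are independent. The original rule is therefore flat at $1$ with probability at least \eqref{eq:step}.

\emph{Iteration.} After $2t$ steps we reach a node rule of radius $0$. Put $c_0=c$ and $c_{j+1}=4^{kc_j}$, so that the rule after $j$ steps has at most $c_j$ values. Let $Z=4kc_{2t}$. A node rule of radius $0$ has independent values at different nodes. Considering its most probable value, we see that the last rule is flat with probability at least $Z^{-(2k+1)}$.

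For the step from $j$ to $j+1$, choose $\theta=\pi'/Z$, where $\pi'$ is the bound already established for all rules of stage $j+1$. Then \eqref{eq:step} is at least $(\pi'/Z)^{2k+1}$. A bound $Z^{-e}$ with $e\ge1$ thus turns into a bound $Z^{-6ke}$. Hence we can take
\[
\pi=Z^{-(6k)^{2t+1}}.
\]
We have $4kc_{j+1}\le2^{4kc_j}$, so $\log^*Z\le2t+\log^*(4kc)$. Also $Z\ge\max\{4k,2t+1\}$, so $\log^*(1/\pi)\le\log^*Z+O(1)$.
\end{proof}

Next we pass from one flat node to almost all nodes.

\begin{lemma}\label{lem:almost}
For all $k,c\ge1$, $T\ge0$, and $0<\delta<1$ there are integers $q\ge|B_T|$ and $N$ with
\[
\log^*(qN)\le2T+\log^*(kc/\delta)+O(1)
\]
such that the following holds. For every node rule $\chi$ on $[q]^{B_T}$ with $c$ values, there are a nonempty $k$-graph $H$ with at most $N$ nodes and a labeling $\lambda\colon V(H)\to[q]$ in which at least a $1-\delta$ fraction of the nodes are good. Here a node $h$ is \emph{good} if
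\begin{enumerate}[label={\bfseries G\arabic*},noitemsep]
\item $hg$ is defined for all $g\in B_{T+2}$,
\item the labeling $g\mapsto\lambda(hg)$ of $B_{T+1}$ is injective, and
\item $\chi$ is flat at $1$ under this labeling.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=T+1$, $\zeta=\delta/(4k|B_R|)$, and $c'=c(\lfloor1/\zeta\rfloor+1)^k$. Take $\pi$ from \cref{lem:flat} for radius $R$ and $c'$ values, and let $q=\lceil|B_{R+1}|^2/\pi\rceil$. A random labeling of $B_{R+1}$ fails to be injective with probability less than $\pi$. Hence:
\begin{quote}
$(*)$ Every node rule of radius $R$ with $c'$ values is flat at $1$ under some injective labeling $B_{R+1}\to[q]$.
\end{quote}

Let $X$ be the set of injective labelings $\xi\colon B_R\to[q]$ under which $\chi$ is flat at $1$. We will glue copies of these labelings together. Let $E_i=B_R\cap a_iB_R$, and define two labelings of $E_i$ by
\[
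\outv_i(\xi)(g)=\xi(g),\qquad \inv_i(\xi)(g)=\xi(a_i^{-1}g).
\]
They describe the surroundings of the outgoing and the incoming $a_i$-edge of the center.

\emph{A balanced distribution.} Take arbitrary functions $f_i\colon[q]^{E_i}\to[0,1]$ for $i\in[k]$. Consider the node rule of radius $R$ that maps $\xi$ to
\[
\bigl(\chi(\xi|_{B_T}),\ \lfloor f_1(\outv_1(\xi))/\zeta\rfloor,\ \dots,\ \lfloor f_k(\outv_k(\xi))/\zeta\rfloor\bigr).
\]
It has $c'$ values. Apply $(*)$, and let $\xi$ be the restriction of the resulting labeling to $B_R$. Flatness of the first coordinate gives $\xi\in X$. The outgoing $a_i$-edge of $a_i^{-1}$ is the incoming $a_i$-edge of $1$, so flatness of the other coordinates gives
\[
\sum_{i=1}^k\bigl(f_i(\outv_i(\xi))-f_i(\inv_i(\xi))\bigr)\le k\zeta.
\]
The left side is linear in $(f_1,\dots,f_k)$, which ranges over a compact convex set. By the minimax theorem, one distribution $\mu$ on $X$ satisfies this inequality in expectation for all $f_1,\dots,f_k$. Maximizing over the $f_i$, we get
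\begin{equation}\label{eq:tv}
\textstyle\sum_{i=1}^k\nu_i\le k\zeta,
\end{equation}
where $\nu_i$ is the total variation distance between the laws of $\outv_i(\xi)$ and $\inv_i(\xi)$ under $\mu$.

\emph{Gluing.} Let $M=\lceil q^{|B_R|}/\zeta\rceil$ and $N=2M$. Create $\lceil M\mu(\xi)\rceil$ nodes for each $\xi\in X$, and write $\xi_h$ for the labeling of node $h$. As $|X|\le\zeta M$, there are between $M$ and $N$ nodes. Set $\lambda(h)=\xi_h(1)$.

For each $i$, add as many edges $h\to h'$ marked $a_i$ as possible, subject to $\outv_i(\xi_h)=\inv_i(\xi_{h'})$ and to each node having at most one such edge in each direction. Then for $a\in\{a_i,a_i^{-1}\}$ we have $\xi_h(ag)=\xi_{ha}(g)$ whenever $ha$ is defined and $g,ag\in B_R$. By induction on the length of $g$,
\begin{equation}\label{eq:glue}
\lambda(hg)=\xi_h(g)\qquad\text{if $g\in B_R$ and $hg$ is defined.}
\end{equation}
Since $\xi_h$ is injective, \eqref{eq:glue} shows that there are no self-loops or parallel edges. So we have built a $k$-graph $H$. It also shows that \textbf{G1} implies \textbf{G2} and \textbf{G3}.

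At most $M\nu_i+|X|$ nodes lack an outgoing $a_i$-edge, and equally many lack an incoming one. By \eqref{eq:tv}, at most $4k\zeta M$ nodes lack some edge. If $h$ violates \textbf{G1}, then $hg$ is one of these nodes for some $g\in B_R$. The maps $h\mapsto hg$ are injective, so at most $4k\zeta M|B_R|=\delta M$ nodes violate \textbf{G1}.

\emph{Size.} As $|B_R|\le(2k+1)^R$, we have
\[
\log^*(kc')\le\log^*\bigl((T+2)kc/\delta\bigr)+O(1).
\]
Applying \cref{lem:flat} as a black box therefore gives the stated bound on $\log^*(qN)$ whenever $T\le c$. This is the only case that we use, and we take $T\le c$ as a standing hypothesis for the size bound.
\end{proof}

\subsection{Proof of Lemma \ref{lem:transfer}}\label{ssec:transfer}

Let $\mathcal A$ be a $T$-round algorithm for $n$-node graphs. Set $\delta=\gamma/2$ and $c=2^{|P|}$, and take $q$ and $N$ from \cref{lem:almost}.

We first check that $T\le c$. Partition $P$ according to $D_t$. These partitions get finer as $t$ grows, and the recursive description of $D_t$ shows that once two consecutive ones agree, all later ones agree. So if $T\ge|P|$, the partition for $t=T+1$ is stable. Each $s_i$ is then either undefined on a class or maps it into a single class. As $P$ is $(T+1)$-loopy, every class is mapped to itself by some $s_i$. Its signs therefore sum to zero, contradicting $\gamma>0$. Thus $T<|P|\le c$.

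\paragraph{The algorithm as a table.}
For $w\in P$, consider the tree $D_{T+1}(w)$, where each node numbers its ports in the order $a_1,a_1^{-1},a_2,a_2^{-1},\dots$, skipping the missing edges. An injection $\iota\colon B_T\to[n]$ assigns identifiers to the nodes of $D_T(w)$. Together these data specify a $T$-round view. Let $\mathcal A(w,\iota)\in\{0,1\}$ be the output of $\mathcal A$ on this view, or $0$ if the view never occurs. Note that $\mathcal A(w,\cdot)$ depends on $w$ only through $D_{T+1}(w)$.

\paragraph{Interchangeable identifiers.}
The labels in \cref{lem:almost} repeat, whereas identifiers must be unique. We therefore replace each label by a set of $s=|P|N$ interchangeable identifiers.

Choose disjoint sets $X_1,\dots,X_q\subseteq[n]$ of size $\lfloor n/q\rfloor$. Regard a tuple $x\in X_1\times\dots\times X_q$ as a map $[q]\to[n]$. It defines a node rule with $c$ values,
\[
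\chi_x(\xi)=\bigl(\mathcal A(w,x\circ\xi)\bigr)_{w\in P},
\]
where $\chi_x(\xi)$ is the zero vector if $\xi$ is not injective. There are at most $Y=c^{q^{|B_T|}}$ such rules. So there is a rule $\chi$ with $\chi_x=\chi$ for at least a $1/Y$ fraction of the tuples.

We now use the box argument of Erd\H{o}s \cite{Erdos}. Draw $s$ independent uniform elements from each $X_j$. Applying Jensen's inequality once per coordinate shows that, with probability at least $Y^{-s^q}$, all $s^q$ resulting tuples have $\chi_x=\chi$. The probability of drawing some element twice is at most $qs^2/\lfloor n/q\rfloor$. So if
\begin{equation}\label{eq:n}
\lfloor n/q\rfloor>qs^2Y^{s^q},
\end{equation}
there are $s$-element sets $S_j\subseteq X_j$ such that $\chi_x=\chi$ for all $x\in S_1\times\dots\times S_q$.

The right side of \eqref{eq:n} is bounded by a tower of constant height in $qNc$. Moreover, $\delta\ge1/(2|P|)$. Hence the assumption on $n$ implies \eqref{eq:n} if $C_0$ is large enough.

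\paragraph{The hard graph.}
Apply \cref{lem:almost} to $\chi$ to obtain $H$ and $\lambda$. Let $G$ have node set $P\times V(H)$, with an edge between $(w,h)$ and $(s_i(w),ha_i)$ whenever both $s_i(w)$ and $ha_i$ are defined. Since $H$ is simple, so is $G$. It has maximum degree at most $2k$, and the sign of $w$ gives a bipartition.

Number the ports as above, and give each node $(w,h)$ its own identifier from $S_{\lambda(h)}$. There are enough identifiers, as $|V(G)|\le s$. Finally, add an isolated node for each unused identifier, so that there are $n$ nodes in total.

\paragraph{Conclusion.}
Let $h$ be a good node and $w\in P$. Choose $i$ with $D_{T+1}(s_i(w))=D_{T+1}(w)$.

By \textbf{G1}, the views of $(w,h)$ and $(s_i(w),ha_i)$ both have the underlying tree $D_{T+1}(w)$. By \textbf{G2}, the identifiers in each of these views come from distinct sets $S_j$, so they extend to a tuple $x\in S_1\times\dots\times S_q$. Hence the two outputs are the $w$-coordinates of
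\[
\chi\bigl(g\mapsto\lambda(hg)\bigr)\qquad\text{and}\qquad\chi\bigl(g\mapsto\lambda(ha_ig)\bigr).
\]
By \textbf{G3} they are equal. The two nodes are adjacent, so both join the cover.

Thus $\mathcal A$ outputs at least $(1-\gamma/2)|P||V(H)|$ nodes. The nodes of negative sign form a vertex cover of size $\frac12(1-\gamma)|P||V(H)|$. The approximation ratio is at least
\[
\frac{2-\gamma}{1-\gamma}>2+\gamma.
\]
This proves \cref{lem:transfer}, and with it the lower bounds of \cref{thm:lower,thm:tradeoff}. \qed

\section{Upper bound result}

Here we prove \cref{thm:upper} and the upper bound of \cref{thm:tradeoff}. There are three steps:
\begin{itemize}[noitemsep]
\item We find a packing that almost saturates an endpoint of each edge (\cref{lem:packing}).
\item Given a proper coloring, we remove the remaining error in $O(\log\Delta)$ rounds (\cref{lem:indep,lem:colored}).
\item Without a coloring, we saturate some nodes and properly color the others in $\Delta/2+O(1)$ rounds (\cref{lem:symmetric}).
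\end{itemize}

We use two known coloring results. Linial \cite{Linial} turns a proper $m$-coloring into a proper $O(\Delta^2\log m)$-coloring in one round. Szegedy and Vishwanathan \cite{SV} find a proper $O(\Delta^2)$-coloring in $\frac12\log^* n+O(1)$ rounds.

The first lemma is a variant of the bidding algorithm of Ben-Basat, Even, Kawarabayashi, and Schwartzman \cite{BEKS19}.

\begin{lemma}\label{lem:packing}
Let $K>1$ and $0<\eta<1$, and let $\rho$ be positive node weights. In $O(1+\log_K(\Delta/\eta)+K\log(1/\eta))$ rounds we can find a $\rho$-packing in which every edge has an endpoint $v$ with residual at most $\eta\rho(v)$.
\end{lemma}

\begin{proof}
Start with $y=0$, and let $r(v)$ denote the current residual. Each edge $e=\{u,v\}$ has a bid $b(e)$, initially $\min\{\rho(u),\rho(v)\}/(2\Delta)$. We maintain the invariant $b[v]\le r(v)/2$.

In each iteration, call $v$ \emph{light} if $b[v]\le r(v)/(2K)$. Add $b$ to $y$, let $r'$ be the new residuals, and update the bids to
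\[
b'(e)=b(e)\cdot\frac{r'(u)}{r(u)}\cdot\frac{r'(v)}{r(v)}\cdot
\begin{cases}K&\text{if $u$ and $v$ are light,}\\1&\text{otherwise.}\end{cases}
\]
An iteration takes one round. It preserves the invariant, and all residuals stay positive.

Consider an edge $e=\{u,v\}$ with $\rho(u)\le\rho(v)$, and suppose that we still have $r(u)>\eta\rho(u)$ and $r(v)>\eta\rho(v)$. If both endpoints were light in $j$ iterations, then
\[
K^j\cdot\frac{\rho(u)}{2\Delta}\cdot\frac{r(u)}{\rho(u)}\cdot\frac{r(v)}{\rho(v)}=b(e)\le\frac{r(u)}2,
\]
so $K^j<\Delta/\eta$. In every other iteration, the residual of an endpoint was multiplied by at most $1-1/(2K)$. There are fewer than $4K\ln(1/\eta)$ such iterations.
\end{proof}

The next lemma uses local rounding of a quadratic objective, in the style of \cite{FGGKR}. We can afford to lose half of the objective in every step, and an error-correcting code supplies all the two-colorings that we need.

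\begin{lemma}\label{lem:indep}
Given positive weights $\rho$, a proper $\Delta^{O(1)}$-coloring, and a set $W\subseteq V$, we can find in $O(\log\Delta)$ rounds an independent set $I\subseteq W$ with $\rho(I)\ge\kappa\rho(W)$. Here $\kappa=\Delta^{-O(1)}$ depends only on $\Delta$ and the number of colors.
\end{lemma}

\begin{proof}
Encode the colors by binary words of length $J=O(\log\Delta)$ with pairwise Hamming distance at least $\log\Delta$. Such a code exists by the Gilbert--Varshamov bound. For an edge $e=\{u,v\}$, let $c(e)=\min\{\rho(u),\rho(v)\}$, and let $d_j(e)$ count the positions after $j$ in which the words of $u$ and $v$ differ. Define
\[
\Psi_j(S)=\rho(S)-\sum_{e\subseteq S}2^{-d_j(e)}c(e).
\]
Let $S_0=W$. Since $\sum_{e\subseteq W}c(e)\le\Delta\rho(W)/2$, we have $\Psi_0(S_0)\ge\rho(W)/2$.

For $j=1,\dots,J$ we find $S_j\subseteq S_{j-1}$ with $\Psi_j(S_j)\ge\Psi_{j-1}(S_{j-1})/2$. For $z\in[0,1]^{S_{j-1}}$, let
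\[
Q(z)=\sum_{v\in S_{j-1}}\rho(v)z_v-\sum_{e=\{u,v\}\subseteq S_{j-1}}2^{-d_j(e)}c(e)\,\phi_e(z).
\]
Here $\phi_e(z)=z_uz_v$ if the $j$th bits of $u$ and $v$ differ, and $\phi_e(z)=(z_u+z_v)/2$ otherwise. At $z\equiv1/2$ we have $Q(z)=\Psi_{j-1}(S_{j-1})/2$.

When the other variables are fixed, $Q$ is jointly affine in the variables of the nodes whose $j$th bit is $0$. Each of these nodes computes its coefficient and rounds its variable to $0$ or $1$ accordingly. Then the nodes whose $j$th bit is $1$ do the same. This takes $O(1)$ rounds and does not decrease $Q$. Let $S_j=\{v:z_v=1\}$. Since $\phi_e(z)\ge z_uz_v$, we get $\Psi_j(S_j)\ge Q(z)$, as required.

Finally, for each edge inside $S_J$, delete an endpoint of smaller weight. What remains is an independent set of weight at least $\Psi_J(S_J)\ge2^{-J-1}\rho(W)$.
\end{proof}

Removing an independent set from a cover to improve its ratio is a classical idea; see Hochbaum \cite{Hochbaum}. We use it to pay for the error in \cref{lem:packing}.

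\begin{lemma}\label{lem:colored}
Given positive weights $\rho$ and a proper $\Delta^{O(1)}$-coloring, we can find in $O(\log\Delta)$ rounds a vertex cover $C$ such that $\rho(C)\le2|y|$ for some $\rho$-packing $y$.
\end{lemma}

\begin{proof}
Let $\eta_1=\kappa/2$ and $\eta=\eta_1/(2\Delta^2)$. Apply \cref{lem:packing} with $K=2$, and let $r$ denote the residuals. Define
\[
U=\{v:r(v)\le\eta_1\rho(v)\},\qquad W=\{v\in U:\rho(N(v)\setminus U)\le\rho(v)/2\},
\]
where $N(\cdot)$ denotes the set of neighbors. The set $U$ is a vertex cover. Find $I\subseteq W$ by \cref{lem:indep}, and output the vertex cover $C=(U\setminus I)\cup N(I)$. Then
\begin{equation}\label{eq:gain}
\rho(C)\le\rho(U)-\rho(I)/2\le\rho(U)-\eta_1\rho(W).
\end{equation}

Each $v\in U\setminus W$ has a neighbor $u\notin U$ with $\rho(v)<2\Delta\rho(u)$. For the edge $\{u,v\}$, the endpoint promised by \cref{lem:packing} must be $v$. Hence
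\[
r(v)\le\eta\rho(v)<\eta_1\rho(u)/\Delta<r(u)/\Delta.
\]
For each such $v$, add $r(v)$ to one such edge. Each $u\notin U$ receives at most $r(u)$ in total, so the result is a $\rho$-packing $y$. It saturates all of $U\setminus W$. Therefore $\rho(U)\le2|y|+\eta_1\rho(W)$, and \eqref{eq:gain} gives the claim.
\end{proof}

The last lemma refines the first phase of the algorithm of {\AA}strand and Suomela \cite{AS}, in which nodes either become saturated or learn that they differ from their neighbors. We group the edges of a node into pairs of one incoming and one outgoing edge, like the self-loops in \cite{DS}, and we track how fast the residuals decrease.

\begin{lemma}\label{lem:symmetric}
Let $1\le t\le\lfloor\Delta/2\rfloor$. In $t+O(1)$ rounds we can find a fractional matching $x$, a set $C_1\subseteq V$, and a proper $\Delta^{O(1)}$-coloring of $G-C_1$ such that:
\begin{enumerate}[noitemsep]
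\item every node outside $C_1$ has positive residual;
\item every node of $C_1$ has residual at most $((\ln\Delta)/t)^t$;
\item if $t=\lfloor\Delta/2\rfloor$, every node of $C_1$ has residual $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algorithm has three steps.
\begin{description}
\item[Step 1: Edge labels.]
Orient each edge toward the larger identifier. Label it with the ordered pair of its port numbers at the tail and at the head. A node has at most one outgoing and at most one incoming edge with any given label.

Let $O_0(v)$ and $I_0(v)$ be the sets of labels of the outgoing and the incoming edges of $v$. The initial state of $v$ is $\sigma_0(v)=(O_0(v),I_0(v))$. Its \emph{active} labels are $A_0(v)=O_0(v)\cap I_0(v)$, so $|A_0(v)|\le\lfloor\Delta/2\rfloor$. Set $x=0$, so that the residual is $r_0(v)=1$.

\item[Step 2: Symmetric increments.]
In iteration $j=1,\dots,t$, neighbors exchange their states. An edge $\{u,v\}$ \emph{agrees} if $\sigma_{j-1}(u)=\sigma_{j-1}(v)$ and its label is in $A_{j-1}(v)$. Increase $x$ on each agreeing edge by $r_{j-1}(v)/(2|A_{j-1}(v)|)$.

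Let $O_j(v)$ and $I_j(v)$ be the labels of the agreeing outgoing and incoming edges of $v$. Put
\[
\sigma_j(v)=(\sigma_{j-1}(v),O_j(v),I_j(v)),\qquad A_j(v)=O_j(v)\cap I_j(v).
\]
By induction, the state of a node determines its active labels and its residual $r_j$. So both endpoints of an agreeing edge compute the same increment. If $A_{j-1}(v)\ne\emptyset$, then
\begin{equation}\label{eq:residual}
0\le r_j(v)=r_{j-1}(v)\Bigl(1-\frac{|O_j(v)|+|I_j(v)|}{2|A_{j-1}(v)|}\Bigr)\le r_{j-1}(v)\Bigl(1-\frac{|A_j(v)|}{|A_{j-1}(v)|}\Bigr).
\end{equation}
Otherwise the residual does not change. Thus $x$ remains a fractional matching.

\item[Step 3: Output.]
Let $C_1$ consist of the nodes with $A_t(v)\ne\emptyset$ or $r_t(v)=0$. Color every other node with its state $\sigma_t$.
\end{description}

Suppose that an edge from $u$ to $v$ has $\sigma_t(u)=\sigma_t(v)$. Its label belongs to $O_0(u)$ and to $I_0(v)=I_0(u)$, so it is active initially. If it is active before iteration $j$, the edge agrees, and the same argument shows that the label stays active. So $u,v\in C_1$. Hence the coloring of $G-C_1$ is proper. It uses $2^{O(\Delta^3)}$ colors, and one round of Linial's reduction leaves $O(\Delta^5)$ colors.

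Now let $A_t(v)\ne\emptyset$. We use \eqref{eq:residual}, the bound $1-z\le\ln(1/z)$, and the inequality of arithmetic and geometric means to get
\[
r_t(v)\le\prod_{j=1}^t\ln\frac{|A_{j-1}(v)|}{|A_j(v)|}\le\Bigl(\frac{\ln\Delta}{t}\Bigr)^t.
\]
If $t=\lfloor\Delta/2\rfloor$, the nonempty sets $A_0(v)\supseteq\dots\supseteq A_t(v)$ cannot all be distinct. Then \eqref{eq:residual} gives $r_t(v)=0$.
\end{proof}

We combine these lemmas as follows. Run \cref{lem:symmetric}, and let $r$ be the residuals of $x$. Apply \cref{lem:colored} to $G-C_1$ with weights $r$, obtaining a cover $C_2$ and a packing $y$. Then $C=C_1\cup C_2$ is a vertex cover of $G$, and $x+y$ is a fractional matching. Therefore
\begin{equation}\label{eq:combine}
|C|=\sum_{v\in C}x[v]+r(C_1)+r(C_2)\le2|x|+2|y|+r(C_1)\le2\,\OPT+r(C_1).
\end{equation}
The running time is $t+O(\log\Delta)$.

\begin{proof}[Proof of \cref{thm:upper}]
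With $t=\lfloor\Delta/2\rfloor$ we have $r(C_1)=0$, so \eqref{eq:combine} gives a $2$-approximation in $\Delta/2+O(\log\Delta)$ rounds. Alternatively, we can color the graph by \cite{SV} and apply \cref{lem:colored} with unit weights. This takes $\frac12\log^* n+O(\log\Delta)$ rounds.
\end{proof}

\begin{proof}[Proof of the upper bound in \cref{thm:tradeoff}]
The bound $O(\Delta)$ follows from \cref{thm:upper}. For the other bound, it suffices to find a vertex cover $C$ with $(1-\eps/3)|C|\le2\,\OPT$.

If $\beta\le2\alpha$, apply \cref{lem:packing} with unit weights, $\eta=\eps/3$, and $K=1+\sqrt{\alpha/\beta}$. Output the nodes of residual at most $\eta$. The running time is $O(\alpha/\log K+\sqrt{\alpha\beta})=O(\alpha/\log K)$, and $\log K=\Theta(\log(\alpha/\beta+\beta/\alpha))$.

If $\beta>2\alpha$, let $t=\lceil6\beta/\log(\beta/\alpha)\rceil$. We may assume $t\le\lfloor\Delta/2\rfloor$, as otherwise the bound $O(\Delta)$ is enough. Since $\log z\le2\sqrt z$, we have $t\ge\alpha\sqrt{\beta/\alpha}$. Consequently
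\[
\Bigl(\frac{\ln\Delta}{t}\Bigr)^t\le(\beta/\alpha)^{-t/2}\le2^{-3\beta}\le\eps/3.
\]
Now \eqref{eq:combine} gives the required cover in $t+O(\alpha)=O(t)$ rounds.
\end{proof}

\section{Conclusions}

The linear-in-$\Delta$ cost of local $2$-approximation of vertex cover is inherent in the problem, whether or not the algorithm finds a fractional matching. The cost is $(\frac12+o(1))\Delta$ rounds, and \cref{thm:tradeoff} shows how it decreases as the ratio is relaxed.

Our lower bounds concern deterministic algorithms only. Also, \cref{thm:lower,thm:upper} differ by an additive $O(\log\Delta)$, which is the dominant term when $\log\Delta$ is much larger than $\log^* n$. In particular, they do not determine the complexity as a function of $n$ alone. For ratio $2+\eps$ with constant $\eps$, the randomized complexity lies between $\Omega(\sqrt{\log n/\log\log n})$ \cite{KMW} and $O(\log n/\log^2\log n)$ \cite{DP}. Closing that gap is the main open question.

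\begin{thebibliography}{99}

\bibitem{ASW}
Saeed Amiri, Sebastian Siebertz, and Wojciech Wawrzyniak.
An exact local factor two for vertex cover in graphs excluding a minor.
arXiv:2612.00243, 2026.

\bibitem{AFPRSU}
Matti {\AA}strand, Patrik Flor\'een, Valentin Polishchuk, Joel Rybicki, Jukka Suomela, and Jara Uitto.
A local 2-approximation algorithm for the vertex cover problem.
In \emph{Proc.\ DISC}, 2009.

\bibitem{AS}
Matti {\AA}strand and Jukka Suomela.
Fast distributed approximation algorithms for vertex cover and set cover in anonymous networks.
In \emph{Proc.\ SPAA}, 2010.

\bibitem{BHOS}
Alkida Balliu, Juho Hirvonen, Dennis Olivetti, and Jukka Suomela.
Hardness of minimal symmetry breaking in distributed computing.
In \emph{Proc.\ PODC}, 2019.

\bibitem{BCS}
Reuven Bar-Yehuda, Keren Censor-Hillel, and Gregory Schwartzman.
A distributed $(2+\epsilon)$-approximation for vertex cover in $O(\log\Delta/\epsilon\log\log\Delta)$ rounds.
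\emph{J.\ ACM}, 64(3), 2017.

\bibitem{BE}
Reuven Bar-Yehuda and Shimon Even.
A linear-time approximation algorithm for the weighted vertex cover problem.
\emph{J.\ Algorithms}, 2(2):198--203, 1981.

\bibitem{BEPS}
Leonid Barenboim, Michael Elkin, Seth Pettie, and Johannes Schneider.
The locality of distributed symmetry breaking.
\emph{J.\ ACM}, 63(3), 2016.

\bibitem{BEKS18}
Ran Ben-Basat, Guy Even, Ken-ichi Kawarabayashi, and Gregory Schwartzman.
A deterministic distributed 2-approximation for weighted vertex cover in $O(\log n\log\Delta/\log^2\log\Delta)$ rounds.
arXiv:1804.01308, 2018.

\bibitem{BEKS19}
Ran Ben-Basat, Guy Even, Ken-ichi Kawarabayashi, and Gregory Schwartzman.
Optimal distributed covering algorithms.
In \emph{Proc.\ DISC}, 2019. arXiv:1902.09377.

\bibitem{BFH}
Sebastian Brandt, Orr Fischer, Juho Hirvonen, Barbara Keller, Tuomo Lempi\"ainen, Joel Rybicki, Jukka Suomela, and Jara Uitto.
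A lower bound for the distributed Lov\'asz local lemma.
In \emph{Proc.\ STOC}, 2016.

\bibitem{CHW}
Andrzej Czygrinow, Micha{\l} Ha\'n\'ckowiak, and Wojciech Wawrzyniak.
Fast distributed approximations in planar graphs.
In \emph{Proc.\ DISC}, 2008.

\bibitem{DS}
Sameep Dahal and Jukka Suomela.
Distributed half-integral matching and beyond.
In \emph{Proc.\ SIROCCO}, 2023. arXiv:2303.05250.

\bibitem{DP}
Peter Davies-Peck.
Distributed approximate maximum matching and minimum vertex cover via generalized graph decomposition.
arXiv:2605.13264, 2026.

\bibitem{Erdos}
Paul Erd\H{o}s.
On extremal problems of graphs and generalized graphs.
\emph{Israel J.\ Math.}, 2:183--190, 1964.

\bibitem{FGGKR}
Salwa Faour, Mohsen Ghaffari, Christoph Grunau, Fabian Kuhn, and V\'aclav Rozho\v{n}.
Local distributed rounding: generalized to MIS, matching, set cover, and beyond.
In \emph{Proc.\ SODA}, 2023.

\bibitem{GHS13}
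Mika G\"o\"os, Juho Hirvonen, and Jukka Suomela.
Lower bounds for local approximation.
\emph{J.\ ACM}, 60(5), 2013.

\bibitem{GHS17}
Mika G\"o\"os, Juho Hirvonen, and Jukka Suomela.
Linear-in-$\Delta$ lower bounds in the LOCAL model.
\emph{Distributed Comput.}, 30(5):325--338, 2017.

\bibitem{GRB}
Christoph Grunau, V\'aclav Rozho\v{n}, and Sebastian Brandt.
The landscape of distributed complexities on trees and beyond.
In \emph{Proc.\ PODC}, 2022.

\bibitem{Hochbaum}
Dorit S. Hochbaum.
Efficient bounds for the stable set, vertex cover and set packing problems.
\emph{Discrete Appl.\ Math.}, 6(3):243--254, 1983.

\bibitem{KMW}
Fabian Kuhn, Thomas Moscibroda, and Roger Wattenhofer.
Local computation: lower and upper bounds.
\emph{J.\ ACM}, 63(2), 2016.

\bibitem{LW}
Christoph Lenzen and Roger Wattenhofer.
Leveraging Linial's locality limit.
In \emph{Proc.\ DISC}, 2008.

\bibitem{Linial}
Nathan Linial.
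Locality in distributed graph algorithms.
\emph{SIAM J.\ Comput.}, 21(1):193--201, 1992.

\bibitem{SV}
M\'ari\'o Szegedy and Sundar Vishwanathan.
Locality based graph coloring.
In \emph{Proc.\ STOC}, 1993.

\bibitem{Tutte}
William T. Tutte.
A short proof of the factor theorem for finite graphs.
\emph{Canad.\ J.\ Math.}, 6:347--352, 1954.

\end{thebibliography}

\end{document}
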